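# Asymptotic stability of dark and black solitons for the one-dimensional NLS with general nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $i\psi_t+\psi_{xx}=f(|\psi|^2)\psi$ with $|\psi|\to1$ at infinity, for any $C^2$ nonlinearity with $f(1)=0<f'(1)$. We prove that every subsonic soliton satisfying the slope condition for orbital stability is asymptotically stable in the energy space. This includes black solitons, and it covers all solitons of the defocusing quintic equation. Outside the integrable cubic case, asymptotic stability was known only near the speed of sound. The main step shows that the linearization at a subsonic soliton never has a nonzero imaginary eigenvalue.

## 1. Introduction

Let $f\in C^2([0,\infty))$ be real, with $f(1)=0$ and $f'(1)>0$. Put $F(\rho)=\int_1^\rho f$ and $c_s=\sqrt{2f'(1)}$. We study
$$i\psi_t+\psi_{xx}=f(|\psi|^2)\psi,\qquad x\in\mathbb R,\tag{1.1}$$
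in the energy space $\mathcal Z=\{\psi\in L^\infty:\psi'\in L^2,\ |\psi|-1\in L^2\}$, with distance
$$d(\psi,\tilde\psi)=\|\psi'-\tilde\psi'\|_2+\big\||\psi|-|\tilde\psi|\big\|_2+|\psi(0)-\tilde\psi(0)|.$$
Each $\psi_0\in\mathcal Z$ generates a unique local solution with $\psi-\psi_0$ continuous in $H^1$ (Zhidkov, Gallo; see [7, Theorem 1]). All solutions below are of this type.

A *soliton* of speed $c_0\in(-c_s,c_s)$ is a nonconstant $U\in\mathcal Z$ such that $U(x-c_0t)$ solves (1.1). It is *black* if it vanishes somewhere. It lies on a $C^1$ branch $U_c$, with $c$ near $c_0$ (Section 2). We write $\rho_c=|U_c|^2$ and $P(c)=\mathcal P(U_c)$, where
$$\mathcal P(\psi)=\lim_{L\to\infty}\Big(\int_{-L}^L\operatorname{Im}(\bar\psi\psi')-\arg\psi(L)+\arg\psi(-L)\Big)\in\mathbb R/2\pi\mathbb Z$$
is the renormalized momentum. The limit exists because $(|\psi|^2-1)(\arg\psi)'$ is integrable near infinity. The distance to the orbit of $U$ is
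$$D(\psi)=\inf_{y,\theta}d\big(e^{-i\theta}\psi(\cdot+y),U\big).$$

### Previous results

Orbital stability holds for general $f$ when $P'(c_0)<0$. This is due to Lin [15] for $c_0\ne0$ and to Chiron [7] for black solitons. For $c_0\neq0$ and $P'(c_0)>0$ the soliton is unstable [15].

Asymptotic stability was known in two situations.

* **The integrable Gross–Pitaevskii equation, $f(\rho)=\rho-1$.** Béthuel, Gravejat and Smets [5] treated $c_0\ne0$, and Gravejat and Smets [11] treated the black soliton. Cuccagna and Jenkins [10] used inverse scattering. Holmer and Malik [12] recently obtained integrated local decay and strong local convergence for $c_0\neq0$.
* **General $f$, with $|c_0|$ close to $c_s$.** This is due to Berthoumieu [4].

For the quintic black soliton, the problem is raised by Alejo and Corcho [1].

### New results

**Theorem 1.** *Let $U$ be any soliton, of speed $c_0$. There are $\delta_0,C>0$ with the following property. Let $\psi$ solve (1.1) on $[0,\infty)$ with $\sup_tD(\psi(t))\le\delta\le\delta_0$. Then there are $C^1$ functions $y,\theta,c$, with $|c-c_0|\le C\delta$, such that*
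$$\Psi=e^{-i\theta(t)}\psi(t,\cdot+y(t)),\qquad \varepsilon=\Psi-U_{c(t)},\qquad M=|\dot y-c|+|\dot\theta|+|\dot c|$$
*satisfy the following.*

*(a) Integrated local decay holds:*
$$\sup_{x_0}\int_0^\infty\!\!\int_{x_0}^{x_0+1}\!\Big(|\varepsilon_x|^2+(|\Psi|^2-\rho_c)^2\Big)dx\,dt+\int_0^\infty\!\big(|\varepsilon(t,0)|^2+M^2\big)dt\le C\delta^2 .$$

*(b) As $t\to\infty$, $M\to0$ and $\varepsilon\to0$ locally uniformly. Moreover $\varepsilon_x$ and $|\Psi|^2-\rho_c$ tend to $0$ weakly in $L^2$.*

*(c) If $P$ is not constant on any interval, then $c(t)$ converges.*

**Theorem 2.** *Suppose $P'(c_0)<0$. If $d(\psi_0,U)$ is small enough, the solution is global and all conclusions of Theorem 1 hold. In particular, for some $c_+$ near $c_0$,*
$$e^{-i\theta(t)}\psi(t,\cdot+y(t))\to U_{c_+}\ \text{locally uniformly},\qquad \dot y\to c_+,\qquad\dot\theta\to0 .$$

**Corollary 3.** *Let $f(\rho)=\sum_j a_j(\rho^{p_j}-1)$ be a finite sum with $a_j>0$ and $p_j\in\{1\}\cup[2,\infty)$. For every $|c_0|<c_s$, including $c_0=0$, there is a unique soliton up to symmetries, and it is asymptotically stable in the sense of Theorem 2.*

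The spectral input is the following theorem on the linearized operator $\mathcal G$, defined in (2.4).

**Theorem 4.** *For every soliton, $\mathcal G$ has no $L^2$ eigenvalue in $i\mathbb R\setminus\{0\}$.*

No symmetry or spatial decay of the perturbation is assumed. We do not treat sonic waves, and we do not claim strong $H^1_{\rm loc}$ convergence pointwise in time.

### Method

We start from Maulén's scheme for the good Boussinesq equation [18], which builds on Martel [16] and Kowalczyk–Martel–Muñoz [13]. A localized momentum identity controls the perturbation up to a local term. One then applies the Hessian of the action to the perturbation, and uses a hierarchy of quadratic identities for these dual variables and their derivatives.

In hydrodynamic variables, (1.1) has the same Hamiltonian structure as the Boussinesq system. At a fixed time frequency we find a hierarchy of four quadratic identities. It closes, through Lagrange's identity, with no sign condition on $f$ (Section 3). A compactness argument in the spirit of Martel–Merle [17] then bounds the local term, and a pigeonhole argument makes the bound quantitative.

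Localized momentum was used for dark solitons in [5, 11]. Embedded eigenvalues for bright solitons were excluded by an ODE argument in [9]. For the Boussinesq equation with power nonlinearity, [3] excludes them using the dual variables and closes a virial estimate by Kato smoothing.

Throughout, $z\cdot w=\operatorname{Re}(\bar zw)$.

## 2. Solitons and the linearized operator

A soliton of speed $c$ solves $U''-icU'=f(\rho)U$, where $\rho=|U|^2$. Hence $U'\in H^1$, and integration gives
$$\operatorname{Im}(\bar UU')=\tfrac c2(\rho-1),\qquad |U'|^2=F(\rho).\tag{2.1}$$
Put $G(\rho)=4\rho F(\rho)/(\rho-1)^2$, so that $G(1)=c_s^2$. Then
$$\rho'^2=\mathcal V_c(\rho):=(\rho-1)^2\big(G(\rho)-c^2\big),\qquad \rho''=\tfrac12\mathcal V_c'(\rho).\tag{2.2}$$
Thus $\rho$ is a homoclinic orbit of a Newton equation. After a translation, $\rho$ is even, $\rho'\ne0$ for $x\neq0$, and $\rho-1$ has a fixed sign. Also $G(\rho(0))=c^2$ and $G'(\rho(0))\neq0$.

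If $\rho(0)=0$, then $c=0$ and $F(0)>0$. After a phase rotation, $U$ is then real and odd.

For $c$ near $c_0$, let $r_c\ge0$ be the root of $G=c^2$ near $\rho(0)$. Up to a fixed phase, define $U_c$ by solving the profile equation with data
$$(U_c,U_c')(0)=\Big(\sqrt{r_c},\ \frac{ic(r_c-1)}{2\sqrt{r_c}}\Big),\quad\text{or}\quad\Big(\frac{ic(1-r_c)}{2\sqrt{F(r_c)}},\ \sqrt{F(r_c)}\Big)\ \text{if $U$ is black}.$$
These data satisfy (2.1). So $U_c$ is a soliton, and it is $C^1$ in $c$.

Set $\Lambda_c=\partial_cU_c$, $\mu=\sqrt{c_s^2-c_0^2}$ and $\mu_0=\mu/2$. For $\pm x>0$,
$$\rho_c'=\mp(\rho_c-1)\sqrt{G(\rho_c)-c^2},\qquad \frac{U_c'}{U_c}=\frac{\rho_c'+ic(\rho_c-1)}{2\rho_c}.$$
Apply Gronwall's lemma to the first equation and to its $c$-derivative, and use the second. We obtain real continuous functions $\tau_\pm(c)$ such that, uniformly for $c$ near $c_0$,
$$|\rho_c-1|+|U_c'|+|\Lambda_c'|+|\Lambda_c-i\tau_\pm(c)U_c|\le Ce^{-\mu_0|x|}\qquad(\pm x\geq0).\tag{2.3}$$
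In particular $P$ is $C^1$. If $U_c$ does not vanish, $P(c)=\frac c2\int(\rho_c-1)^2/\rho_c$.

In the rest of this section and in Sections 3–4, $c=c_0$, and we drop the subscript. Define the real-linear operators
$$\mathcal Hu=-u''+icu'+f(\rho)u+2f'(\rho)(U\cdot u)U,\qquad \mathcal G=-i\mathcal H.\tag{2.4}$$
For spectral statements we identify $\mathbb C$ with $\mathbb R^2$ and complexify. Differentiating the profile equation gives
$$\mathcal GU'=\mathcal G(iU)=0,\qquad\mathcal G\Lambda=-U'.$$
The space $\mathcal N=\operatorname{span}_{\mathbb R}\{U',iU,\Lambda\}$ has dimension three. It satisfies $\mathcal G\mathcal N\subset\mathcal N$ and $\mathcal G^2\mathcal N=0$.

## 3. Proof of Theorem 4

**Lemma 5.** *Let $h,m,N>0$ and $\gamma$ be continuous real functions on $(-\infty,0)$. Let $(b,z,r,W)$ be a complex solution of*
$$b'=hz,\qquad z'=mr,\qquad r'=hW+i\gamma b,\qquad W'=Nb+i\gamma z.\tag{3.1}$$
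*Suppose that $\operatorname{Im}(\bar zr-\bar bW)\to0$ at $-\infty$, and that*
$$X_1=b\cdot z,\qquad X_2=b\cdot r,\qquad X_3=z\cdot r+b\cdot W,\qquad X_4=z\cdot W$$
*are positive near $-\infty$. Then all $X_j$ are positive and increasing on $(-\infty,0)$.*

*Proof.* Both $\operatorname{Im}(\bar zr)$ and $\operatorname{Im}(\bar bW)$ have derivative $h\operatorname{Im}(\bar zW)+\gamma X_1$. They are therefore equal; call their common value $K$. Lagrange's identity in the plane reads
$$(b\cdot z)(W\cdot r)-(b\cdot r)(W\cdot z)=\operatorname{Im}(\bar bW)\operatorname{Im}(\bar zr).$$
It gives $X_1\,(r\cdot W)=X_2X_4+K^2$.

When we differentiate the $X_j$, all terms containing $\gamma$ cancel. As long as $X_1>0$,
$$\begin{aligned}X_1'&=h|z|^2+mX_2, & X_2'&=hX_3,\\ X_3'&=m|r|^2+N|b|^2+2hX_4, & X_4'&=m\frac{X_2X_4+K^2}{X_1}+NX_1.\end{aligned}$$
All four functions increase while they are all positive. Hence none has a first zero. ∎

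Now suppose $\mathcal Gu=\lambda u$, with $\lambda=i\omega$, $\omega\in\mathbb R\setminus\{0\}$ and $0\neq u\in L^2$. By ellipticity $u\in H^2$. By ODE uniqueness, $u$ does not vanish identically on either half-line.

**Step 1: dual variables.** For $x\ne0$ and $\xi=a+i\varphi$ with $a,\varphi$ real, (2.1) gives
$$\bar U\mathcal G(U\xi)=i(\rho\xi')'+c\xi'-2i\rho^2f'(\rho)a.$$
After complexification, the eigenvalue equation becomes a system for complex $a,\varphi$:
$$\lambda\rho a=ca'-(\rho\varphi')',\qquad \lambda\rho\varphi=c\varphi'+(\rho a')'-2\rho^2f'(\rho)a.\tag{3.2}$$
Put $b=\rho\varphi'-ca$, $q=\rho'/\rho$ and $V=2\rho^2f'(\rho)-c^2/\rho$. Then
$$b'=-\lambda\rho a,\qquad (\rho a')'-Va=\lambda\rho\varphi-cb/\rho,\qquad(\rho q')'-Vq=0.$$
The last equation follows from $\mathcal GU'=0$. Consequently
$$[\rho(qa'-q'a)]'=\rho'(\lambda\varphi-cb/\rho^2).$$

Let the constant $s=\pm1$ be the sign of $\rho'$ on $(-\infty,0)$, and set
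$$z=-s\lambda a/q,\qquad r=-s\lambda\rho(qa'-q'a),\qquad W=\omega^2\varphi.$$
Up to constant factors, $W$ and $b$ are the components of the hydrodynamic Hessian applied to the eigenfunction. The preceding equations and $\varphi'=(b+ca)/\rho$ give (3.1) on $(-\infty,0)$, with
$$h=|\rho'|,\qquad m=\rho/h^2,\qquad N=\omega^2/\rho,\qquad\gamma=c\omega h/\rho^2 .$$

**Step 2: behavior at $-\infty$.** The limiting system of (3.2) has characteristic equation
$$k^4-\mu^2k^2-2ic\omega k-\omega^2=0.\tag{3.3}$$
With $k=i\zeta$, the left side is $\zeta^4+\mu^2\zeta^2+2c\omega\zeta-\omega^2$. This real polynomial is strictly convex and negative at $0$. So it has two simple real roots and one pair of nonreal roots. Thus (3.3) has two simple imaginary roots, a root $k=\alpha+i\beta$ with $\alpha>0$, and the root $-\bar k$. Dividing (3.3) by $k$ and taking real parts gives
$$\alpha^2=\mu^2+3\beta^2+\omega^2/|k|^2.\tag{3.4}$$

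We use Levinson's theorem [8, Chapter 3]. An integrable perturbation of a constant system with simple eigenvalues $k_j$ and eigenvectors $v_j$ has a basis of solutions $e^{k_jx}(v_j+o(1))$.

Since $(a,\varphi,a',\varphi')\to0$ at $-\infty$, it equals $e^{kx}\big((a_0,\varphi_0,ka_0,k\varphi_0)+o(1)\big)$. Here $(a_0,\varphi_0)\neq0$ and $(\lambda-ck)a_0+k^2\varphi_0=0$, so $a_0\ne0$. Normalize $-\lambda a_0=k$. Since $q'/q\to\mu$,
$$e^{-kx}\,(b,\ hz,\ r/h,\ W)\to\big(1,\ k,\ k(k-\mu),\ W_0\big),$$
where, by (3.3),
$$W_0=\frac{\omega^2}k+ic\omega=\frac12\Big(k^3-\mu^2k+\frac{\omega^2}k\Big).$$
In particular $\bar zr$ and $\bar bW$ tend to zero. The four quantities $e^{-2\alpha x}(hX_1,\,X_2/h,\,X_3,\,2hX_4)$ tend respectively to
$$\alpha,\qquad \alpha(\alpha-\mu)-\beta^2,\qquad |k|^2(\alpha-\mu)+\frac{\omega^2\alpha}{|k|^2},\qquad |k|^2(\alpha^2-\beta^2-\mu^2)+\omega^2\frac{\alpha^2-\beta^2}{|k|^2}.$$
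All are positive by (3.4). For the second, use $\alpha(\alpha-\mu)\ge\frac12(\alpha^2-\mu^2)>\frac32\beta^2$. Lemma 5 gives $X_2(0^-)>0$.

**Step 3: reflection.** System (3.2) is invariant under
$$(a,\varphi)(x)\mapsto\big(\overline{a(-x)},-\overline{\varphi(-x)}\big).$$
This map sends $(b,r)(x)$ to $(\overline{b(-x)},-\overline{r(-x)})$, and hence $X_2(x)$ to $-X_2(-x)$. Step 2, applied to the reflected solution, gives $X_2(0^+)<0$.

However, $X_2=b\cdot r$ is continuous at $0$. This is clear if $\rho(0)>0$. If $U$ is black, write $u=(u_1,u_2)=(Ua,U\varphi)$. Then
$$b=Uu_2'-U'u_2,\qquad r=-2s\lambda(U'u_1'-U''u_1),$$
and both are continuous. This contradiction proves Theorem 4. ∎

## 4. A linear Liouville theorem

Fix any $\kappa\in(0,\mu_0/2]$. Let $X$ be the real Hilbert space with norm
$$\|u\|_X^2=|u(0)|^2+\int e^{\kappa|x|}\big(|u'|^2+(U\cdot u)^2\big).$$
Its elements are bounded and have limits at $\pm\infty$. Let $X_\infty=\{u:\mathcal G^ju\in X\text{ for all }j\geq0\}$. By (2.3), $\mathcal N\subset X_\infty$.

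**Lemma 6.** *Let $u\in X_\infty$.*

*(i) $|\mathcal Gu(x)|\le Ce^{-\kappa|x|/2}\|\mathcal Gu\|_X$, and $u'$ and $U\cdot u$ tend to $0$ at $\pm\infty$.*

*(ii) If $\mathcal Gu\in\mathcal N$, then $u\in\mathcal N$.*

*Proof.* (i) Both $u'$ and $\mathcal Gu-iu''$ lie in $L^2$. So the translates of $\mathcal Gu$ to $\pm\infty$ tend to zero as distributions, and the limits of $\mathcal Gu\in X$ vanish. Integrating $(\mathcal Gu)'$ from infinity gives the bound. It follows that $u'$ and $U\cdot u$ lie in $H^1$.

(ii) The form $\Omega(u,g)=g\cdot u'-g'\cdot u-c\,g\cdot iu$ is antisymmetric and nondegenerate on Cauchy data. It satisfies
$$\partial_x\Omega(u,g)=u\cdot\mathcal Hg-g\cdot\mathcal Hu.$$
For $g\in\{U',iU\}$ we have $\mathcal Hg=0$, and $\Omega(u,g)\to0$ at $\pm\infty$ by (i). Therefore $v=\mathcal Gu$ satisfies
$$\int\operatorname{Im}(\bar vU')=0,\qquad\int U\cdot v=0.$$

Write $v=\alpha_1U'+\alpha_2iU+\alpha_3\Lambda$. Differentiating the first identity in (2.1) with respect to translation, phase and speed gives
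$$\operatorname{Im}(\bar vU'+\bar Uv')=c\,U\cdot v+\tfrac12\alpha_3(\rho-1).$$
Integrate, using that $v\to0$ at infinity. We get $\alpha_3\int(\rho-1)=0$. Since $\rho-1$ has a fixed sign, $\alpha_3=0$. The decay of $v$ then forces $\alpha_2=0$.

Now $\tilde u=u+\alpha_1\Lambda$ solves $\mathcal H\tilde u=0$, and $\Omega(\tilde u,U')=\Omega(\tilde u,iU)=0$. In the four-dimensional solution space, these two conditions define a plane. That plane contains $U'$ and $iU$. Hence $\tilde u\in\operatorname{span}\{U',iU\}$. ∎

**Proposition 7.** *Let $u:\mathbb R\to X$ and $p:\mathbb R\to\mathcal N$ satisfy $u_t=\mathcal Gu+p$ in distributions, and*
$$\int_{\mathbb R}\frac{\|u(t)\|_X^2+\|p(t)\|_X^2}{1+t^2}\,dt<\infty.$$
*Then $u(t)\in\mathcal N$ for almost every $t$.*

*Proof.* Convolving in time with $C_c^\infty$ functions, we may assume that $u$ and $p$ are smooth in $t$, with all derivatives $O(1+|t|)$ in $X$. By induction from the equation, the same holds for every $\mathcal G^ju$.

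Put $v=\mathcal G^2u$, so that $v_t=\mathcal Gv$. Let $\sigma=\kappa/4$ and $H^j_\sigma=\{g:\cosh(\sigma x)g\in H^j\}$. Lemma 6(i) bounds $v$ and $\mathcal Gv$ in $H^0_\sigma$. The $X$ norm bounds $v'$, and (2.4) then bounds $v''$. Thus $\|v(t)\|_{H^2_\sigma}\le C(1+|t|)$. The Fourier transform $\hat v$ in time is an $H_\sigma^2$-valued tempered distribution, and $(\mathcal G-i\omega)\hat v=0$.

Fix $\omega_0\ne0$. By (3.4), equation (3.3) has no root with real part $\pm\sigma$. Conjugate the limiting operators of $\mathcal G-i\omega_0$ at $\pm\infty$ by $e^{\pm\sigma x}$. Their symbols are then invertible, with inverses $O((1+|\xi|)^{-2})$. Plancherel's theorem and a partition of unity give, for some $L$,
$$\|g\|_{H^2_\sigma}\le C\|(\mathcal G-i\omega_0)g\|_{H^0_\sigma}+C\|g\|_{H^1(-L,L)}.$$
By Theorem 4, $\mathcal G-i\omega_0$ is injective. Rellich's theorem therefore removes the last term. So $\mathcal G-i\omega_0$ has a bounded left inverse $B:H^0_\sigma\to H^2_\sigma$, and
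$$\big(1-i(\omega-\omega_0)B\big)\hat v=0.$$
For $\omega$ near $\omega_0$, this operator on $H^2_\sigma$ has an inverse that is smooth in $\omega$. Hence $\hat v=0$ near $\omega_0$.

Thus $\hat v$ is supported at $0$. By the growth bound, $v$ is affine in $t$. So $\mathcal G^4u=v_{tt}=0$, and Lemma 6(ii), applied four times, gives $u(t)\in\mathcal N$. ∎

## 5. Modulation and virial estimates

Let $\psi$ be as in Theorem 1. Constants below do not depend on $\psi$, $\delta$ or time.

### 5.1. Modulation

Since $0\ne U'\in L^2$, we have the following fact:
$$\|e^{-i\theta}U'(\cdot+y)-U'\|_2\to0\quad\Longrightarrow\quad(y,e^{i\theta})\to(0,1).\tag{5.1}$$
Choose $g_1,g_2,g_3\in C_c^\infty$ dual to $U',iU,\Lambda$ for the pairing $\int u\cdot g$. We impose
$$\int\varepsilon\cdot g_l=0,\qquad l=1,2,3.\tag{5.2}$$

To solve these equations, fix $t$ and take $(y_0,\theta_0)$ giving distance at most $2\delta$ in the definition of $D$. The left side of (5.2) is $O(\delta)$ at $(y_0,\theta_0,c_0)$. On a fixed small neighborhood, its Jacobian in $(y,\theta,c)$ is close to $\operatorname{diag}(1,-1,-1)$. So it has a unique zero there, at distance $O(\delta)$.

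By (5.1), this zero does not depend on the choice of $(y_0,\theta_0)$, modulo $2\pi$ in $\theta$. It is $C^1$ in time because $\psi\in C^1_tH^{-1}_{\rm loc}$. We obtain $\|\Psi\|_\infty\le C$ and
$$|c-c_0|+\|\varepsilon_x\|_2+\big\||\Psi|^2-\rho_c\big\|_2\le C\delta,\qquad|\varepsilon(t,x)|\le C\delta(1+|x|)^{1/2}.\tag{5.3}$$

With $\mathsf f(z)=f(|z|^2)z$, the equation for $\varepsilon$ is
$$\begin{aligned}\varepsilon_t&=i\varepsilon_{xx}+\dot y\varepsilon_x+\mathsf g,\\ \mathsf g&=-i\big[\mathsf f(U_c+\varepsilon)-\mathsf f(U_c)\big]-i\dot\theta\varepsilon+(\dot y-c)U_c'-i\dot\theta U_c-\dot c\Lambda_c.\end{aligned}\tag{5.4}$$
Fix $R_0$ such that the $g_l$ are supported in $(-R_0,R_0)$ and $\rho_c\ge\frac12$ for $|x|\ge R_0$. Pair (5.4) with the $g_l$ and move the derivatives onto them. This gives $M\le C\|\varepsilon\|_{L^2(-R_0,R_0)}+C\delta M$. Hence
$$M\le C\|\varepsilon\|_{L^2(-R_0,R_0)}\le C\delta,\qquad|\mathsf g|\le C(|\varepsilon|+M).\tag{5.5}$$

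### 5.2. The momentum identity away from the core

For $|x|>R_0$, set
$$\Phi=\Psi/U_c,\qquad n=A^2=|\Phi|^2,\qquad\eta=n-1,\qquad\mathcal E=|\Phi_x|^2+\eta^2,$$
with $A\geq0$. Since $\Phi_x=\varepsilon_x/U_c-\varepsilon U_c'/U_c^2$, estimates (2.3) and (5.3) give $\int\mathcal E\le C\delta^2$. Hence $\|\eta\|_\infty\le C\delta$, and $w=\operatorname{Im}(\Phi_x/\Phi)$ is well defined.

On $\pm x>R_0$, direct substitution gives
$$i\Phi_t-i\dot y\Phi_x+\Phi_{xx}=\big(f(n)+\dot\theta+\dot c\,\tau_\pm(c)+\mathcal R\big)\Phi,\tag{5.6}$$
where
$$\mathcal R=f(\rho_cn)-f(\rho_c)-f(n)+\frac{U_c'}{U_c}\Big(i(\dot y-c)-2\frac{\Phi_x}\Phi\Big)-i\dot c\Big(\frac{\Lambda_c}{U_c}-i\tau_\pm(c)\Big).$$
The sum of the first three terms vanishes when $\rho_c=1$ or $n=1$. Since $f\in C^2$, it is $O(|\rho_c-1||\eta|)$. Therefore
$$|\mathcal R|\le Ce^{-\mu_0|x|}\big(\sqrt{\mathcal E}+M\big).\tag{5.7}$$

Write $\mathcal R=\mathcal R_1+i\mathcal R_2$. Equation (5.6) becomes
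$$\eta_t-\dot y\eta_x=-2(nw)_x+2n\mathcal R_2,\qquad w_t-\dot yw_x=-\big(w^2+f(n)-A_{xx}/A+\mathcal R_1\big)_x .$$
Put $\Gamma=\frac12(\eta-\log n)$, so that $0\le\Gamma\le\eta^2$. We have the identities
$$2(nw)_xw+\eta(w^2)_x=\big((2n-1)w^2\big)_x,\qquad\eta f(n)_x=\big(\eta f(n)-F(n)\big)_x,$$
$$\eta\,(A_{xx}/A)_x=\Gamma_{xxx}-\big((2+1/n)A_x^2\big)_x.$$
Let $\phi$ be smooth, bounded with bounded derivatives, and supported in $|x|\geq R_0+1$. Then
$$\frac d{dt}\int\phi\,\eta w=\int\phi'\mathcal T-\int\phi'''\Gamma+\int\big(2\phi nw\mathcal R_2+(\phi\eta)_x\mathcal R_1\big),\tag{5.8}$$
where
$$\mathcal T=(2n-1)w^2-\dot y\,\eta w+\eta f(n)-F(n)+(2+1/n)A_x^2.$$

To justify (5.8) at energy regularity, first take $\phi$ compactly supported and mollify $\Phi$ in $x$. The mollified function solves (5.6) with a remainder that converges to $\mathcal R$ in $C_tL^2_{\rm loc}$. The time-integrated identity is continuous in $(\Phi,\mathcal R)\in C_t(H^1_{\rm loc}\times L^2_{\rm loc})$, so it passes to the limit. Dominated convergence removes the compact support. The identities (5.12) and (7.1) below are justified in the same way.

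Now
$$\mathcal T=w^2-c_0\eta w+\tfrac14c_s^2\eta^2+3A_x^2+O(\delta\mathcal E).$$
Since $|c_0|<c_s$, there is $\nu>0$ such that $\mathcal T\ge3\nu\mathcal E$ for small $\delta$. Fix $\kappa=\min(\sqrt\nu,\mu_0/2)$.

For $Y\geq0$, let $S_Y(x)=e^{\kappa x}/(1+e^{\kappa(x-Y)})$. Elementary computation gives, for $x\geq0$,
$$S_Y\le\min(e^{\kappa x},e^{\kappa Y}),\qquad|S_Y'''|\le\kappa^2S_Y',\qquad S_Y\le\tfrac2\kappa e^{\kappa x}S_Y'.$$
Also $S_Y'\ge\frac\kappa4e^{\kappa x}$ for $x\le Y$.

Let $\zeta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $R\ge R_0+1$, define
$$\phi^+(x)=\zeta(x-R)S_Y(x),\qquad\phi^-(x)=-\phi^+(-x),$$
$$I_Y^\pm=\int\phi^\pm\eta w,\qquad\ell(t)=\int_{|x|\le R+2}|\varepsilon|^2.$$
Both weights are nondecreasing. For $\phi=\phi^\pm$, (5.7) bounds the last integral in (5.8) by
$$C\int(|\phi|+\phi')e^{-\mu_0|x|}(\mathcal E+M^2)\le Ce^{-\mu_0R/2}\int\phi'\mathcal E+CM^2,$$
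with $C$ independent of $R$ and $Y$. Fix $R$ so that $Ce^{-\mu_0R/2}\le\nu$. From now on constants may depend on $R$, but not on $Y$.

Derivatives of $\zeta$ contribute only on $R\le|x|\le R+1$, and $|\eta|\le C|\varepsilon|$. So $\int|\phi'''|\Gamma\le\nu\int\phi'\mathcal E+C\ell$. Together with (5.5), this proves
$$\frac d{dt}I_Y^\pm\ge\nu\int(\phi^\pm)'\mathcal E-C\ell,\qquad|I_Y^\pm|\le Ce^{\kappa Y}\delta^2.\tag{5.9}$$
Integrating in time,
$$\int_0^T\!\!\int_{R+1\le|x|\le Y}e^{\kappa|x|}\mathcal E\le C\Big(e^{\kappa Y}\delta^2+\int_0^T\ell\Big).\tag{5.10}$$

### 5.3. Including the core

Define
$$\mathcal W_Y(t)=\|\varepsilon\|_{L^\infty(-Y,Y)}^2+\int_{-Y}^Ye^{\kappa|x|}\Big(|\varepsilon_x|^2+(|\Psi|^2-\rho_c)^2\Big)dx.$$

**Lemma 8.** *For all $T>0$ and $Y\geq R+2$,*
$$\int_0^T\mathcal W_Y\le C\Big(e^{\kappa Y}\delta^2+\int_0^T\ell\Big).\tag{5.11}$$

*Proof.* Take a real $\chi\in C_c^\infty(-R-2,R+2)$ with $\chi(x)=x$ for $|x|\le R+1$. Let $J=\int\chi\operatorname{Im}(\bar\varepsilon\varepsilon_x)$, so that $|J|\le C\delta^2$. By (5.4),
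$$\dot J=\int\Big(2\chi'|\varepsilon_x|^2-\tfrac12\chi'''|\varepsilon|^2-\dot y\chi'\operatorname{Im}(\bar\varepsilon\varepsilon_x)+\operatorname{Im}\big[\bar{\mathsf g}(2\chi\varepsilon_x+\chi'\varepsilon)\big]\Big).\tag{5.12}$$
On $R+1\le|x|\le R+2$ we have $|\varepsilon_x|^2\le C(\mathcal E+|\varepsilon|^2)$. By (5.5) and Young's inequality,
$$\int_{|x|\le R+1}|\varepsilon_x|^2\le\dot J+C\int_{R+1\le|x|\le R+2}\mathcal E+C\ell.$$
With (5.10), this bounds the time integral of
$$\mathcal W_Y^*=\|\varepsilon\|^2_{H^1(-R-1,R+1)}+\int_{R+1\le|x|\le Y}e^{\kappa|x|}\mathcal E$$
by the right side of (5.11).

Integrating $\Phi_x$ from $\pm(R+1)$ and using Cauchy–Schwarz gives $|\Phi-1|^2\le C\mathcal W_Y^*$ on $R+1\le|x|\le Y$. There $\varepsilon=U_c(\Phi-1)$ and $|\Psi|^2-\rho_c=\rho_c\eta$. By (2.3), $\mathcal W_Y\le C\mathcal W_Y^*$. ∎

## 6. Control of the local term

**Proposition 9.** *If $\delta_0$ is small enough, then $\int_0^\infty\ell\,dt\le C\delta^2$.*

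*Proof.* Suppose not. Then there are solutions $\psi_k$, with $\delta_k\to0$, and finite times $T_k$ such that $L_k=\int_0^{T_k}\ell_k$ satisfies $L_k/\delta_k^2\to\infty$. Define $Y_k,H_k\to\infty$ by
$$e^{\kappa Y_k}=H_k^2=L_k/\delta_k^2.$$
Let $\mathcal W_k$ be the quantity $\mathcal W_{Y_k}$ for $\psi_k$. Lemma 8 gives $\int_0^{T_k}\mathcal W_k\le CL_k$.

**Choice of a time.** Put
$$\mathsf A_k(s)=\int_s^{s+1}\ell_k\,dt,\qquad\mathsf B_k(s)=\int_0^{T_k}\frac{\mathcal W_k(t)}{1+(t-s)^2}\,dt.$$
Since $\ell_k\le C\delta_k^2$, we have $T_k\geq H_k^2/C$. For large $k$,
$$\int_{H_k}^{T_k-H_k}\mathsf A_k\ge L_k-CH_k\delta_k^2\ge\tfrac12L_k,\qquad\int_{\mathbb R}\mathsf B_k\le CL_k.$$
So there is $s_k\in[H_k,T_k-H_k]$ with $\mathsf B_k(s_k)<C'\mathsf A_k(s_k)$, where $C'$ does not depend on $k$. In particular $\mathsf A_k(s_k)>0$.

**Normalization.** Shift time by $s_k$ and put $u_k=\varepsilon_k/\sqrt{\mathsf A_k(s_k)}$. Then
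$$\int_0^1\!\!\int_{|x|\le R+2}|u_k|^2=1.\tag{6.1}$$
Since $|\Psi|^2-\rho_c=(2U_c+\varepsilon)\cdot\varepsilon$, we also have
$$\int_{-H_k}^{H_k}\bigg[\|u_k\|_{L^\infty(-Y_k,Y_k)}^2+\int_{-Y_k}^{Y_k}e^{\kappa|x|}\Big(|\partial_xu_k|^2+\big((2U_{c_k}+\varepsilon_k)\cdot u_k\big)^2\Big)dx\bigg]\frac{dt}{1+t^2}\le C'.\tag{6.2}$$
By (5.5), $M_k/\sqrt{\mathsf A_k(s_k)}$ is bounded in $L^2\big((-H_k,H_k),dt/(1+t^2)\big)$. By (5.4), $\partial_tu_k$ is locally bounded in $L^2_tH^{-1}_x$.

**The limit.** By the Aubin–Lions lemma [2, 14], a subsequence of $u_k$ converges strongly in $L^2_{\rm loc}(\mathbb R^2)$ to some $u$. By (6.1), $u\ne0$. We may also assume that the three normalized modulation coefficients converge weakly in $L^2_{\rm loc}$.

By (5.3) and (5.5), $c_k\to c_0$, $\dot y_k\to c_0$ and $\dot\theta_k\to0$ uniformly, and $\varepsilon_k\to0$ locally uniformly. Passing to the limit in (5.4) gives $u_t=\mathcal Gu+p$, with $p(t)\in\mathcal N$. Lower semicontinuity in (6.2), and in the bound for $M_k$, gives the integrability required in Proposition 7.

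Hence $u(t)\in\mathcal N$ for almost every $t$. But (5.2) passes to the limit, so $u=0$. This is a contradiction. ∎

## 7. Proof of Theorem 1

**(a)** Lemma 8 and Proposition 9 give $\int_0^\infty\mathcal W_Y\le Ce^{\kappa Y}\delta^2$. Taking $Y=|x_0|+R+2$ bounds the first term in (a). Taking $Y=R+2$ and using (5.5) bounds the second.

**(b)** Let $\chi\in C_c^\infty$ be real, and let $Y$ be large. By (5.4) and (5.5), the function $\int\chi^2|\varepsilon|^2$ and its time derivative are both $O(\mathcal W_Y)$. They are integrable in time, so $\int\chi^2|\varepsilon|^2\to0$. All claims in (b) now follow from (5.3) and (5.5).

**(c)** We first check that $\mathcal P$ is conserved. Let $\chi\in C_c^\infty$ be even and equal to $1$ near $0$, and put $\chi_L=\chi(\cdot/L)$. On a compact time interval, $|\psi|\ge\frac12$ for large $|x|$, and we choose $\arg\psi$ continuously there. With $\varrho=|\psi|^2$ and $L$ large, (1.1) gives
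$$\begin{aligned}\frac d{dt}\int\big(\chi_L\operatorname{Im}(\bar\psi\psi_x)+\chi_L'\arg\psi\big)={}&\int\chi_L'\Big(2|\psi_x|^2+\operatorname{Re}\frac{\psi_x^2}{\psi^2}+(\varrho-1)f(\varrho)-F(\varrho)\Big)\\&-\frac12\int\chi_L'''(\varrho-1-\log\varrho).\end{aligned}\tag{7.1}$$
The right side is $O(1/L)$. The integral on the left tends to a representative of $\mathcal P(\psi)$ as $L\to\infty$. So $\mathcal P(\Psi(t))=\mathcal P(\psi(t))$ is constant.

By (5.9) and Proposition 9, $I_0^\pm(t)+C\int_0^t\ell$ is nondecreasing and bounded. Hence $I_0^\pm(t)$ converges to a limit $I^\pm_\infty$. The weights $|\phi^\pm|$ for $Y=0$ tend to $1$ exponentially at $\pm\infty$, and $\eta\to0$ locally uniformly. Therefore
$$\int_{|x|>R}\eta w\to I^+_\infty-I^-_\infty.$$

Put $v_c=\operatorname{Im}(U_c'/U_c)$. Expanding $(\rho_cn-1)(v_c+w)$ gives
$$\mathcal P(\Psi)=\int_{-R}^R\operatorname{Im}(\bar\Psi\Psi_x)-\big[\arg\Psi\big]_{-R}^R+\int_{|x|>R}\Big((\rho_c-1)v_c+\eta w+\rho_cv_c\eta+(\rho_c-1)nw\Big).$$
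By (b), $w\rightharpoonup0$ in $L^2$. With (2.3), this shows that the integrals of the last two terms tend to $0$. Thus every limit point $c_*$ of $c(t)$ satisfies
$$P(c_*)=\mathcal P(\psi(0))-I_\infty^++I_\infty^-.$$
The limit points form an interval on which $P$ is constant. By hypothesis this interval is a point. ∎

## 8. Proofs of Theorem 2 and Corollary 3

We use the following result of Lin and Chiron. For $c_0>0$ see [15] and [7, §1.2]; for the black soliton see [7, Theorem 24].

> *Suppose that $0<c_0<c_s$ or that $U$ is black, and that $P'(c_0)<0$. For every $\epsilon>0$, if $d(\psi_0,U)$ is small enough, the solution is global and $\sup_{t\ge0}\inf_{y,\theta}d(\psi(t),e^{i\theta}U(\cdot-y))\le\epsilon$.*

Negative speeds follow by the reflection $x\mapsto-x$. A nonvanishing soliton with $c_0=0$ has $P'(0)=\frac12\int(\rho-1)^2/\rho>0$, so this case does not arise.

**Proof of Theorem 2.** The quoted distance evaluates its third term at $x=0$, while $D$ evaluates it at the center of the soliton. We reconcile the two. Let $D_0$ be defined as $D$, with the third term of $d$ omitted. The quoted result makes $\sup_tD_0(\psi(t))$ as small as we wish.

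We claim that, for a small fixed $\epsilon_0$, the conditions $D(\psi_k)\le\epsilon_0$ and $D_0(\psi_k)\to0$ imply $D(\psi_k)\to0$.

After applying symmetries, $\psi_k'\to U'$ and $|\psi_k|-|U|\to0$ in $L^2$. The sequence $\psi_k(0)-U(0)$ is then bounded. Any limit point $z$ satisfies $|U+z|=|U|$, that is, $2U\cdot z+|z|^2\equiv0$. Differentiating confines $z$ to a real line, on which this equation has at most one nonzero solution. On the other hand, (5.1) and $D(\psi_k)\le\epsilon_0$ make $|z|$ arbitrarily small when $\epsilon_0$ is small. Hence $z=0$, which proves the claim.

It follows that $\inf\{D_0(\psi):D(\psi)=\delta\}>0$ for each $\delta\in(0,\epsilon_0]$. The function $D(\psi(t))$ is continuous in $t$. So it stays below $\delta$ if $d(\psi_0,U)$ is small enough. Theorem 1 applies, and part (c) holds because $P'\ne0$ near $c_0$. ∎

**Proof of Corollary 3.** Taylor's formula gives $G(\rho)=4\rho Q(\rho)$, where
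$$Q(\rho)=\sum_ja_jp_j\int_0^1(1-s)(1-s+s\rho)^{p_j-1}ds.$$
So $G(0)=0$ and $G'>0$. By Section 2, there is exactly one soliton for each $|c|<c_s$, up to symmetries. It is black when $c=0$.

Each integrand is a log-convex function of $\log\rho$, hence so is $Q$. Thus $\rho Q'/Q$ is nonnegative and nondecreasing. Define $\Xi\in C^1([0,c_s^2])$ by
$$\Xi(G(\rho))=\frac{1-\rho}{1+\rho Q'(\rho)/Q(\rho)}.$$
Then $\Xi'<0$ and $\Xi(c_s^2)=0$. For $c>0$, (2.2) and the substitution $G(\rho)=c^2\tau$ give
$$P(c)=c\int_{r_c}^1\frac{(1-\rho)\,d\rho}{\rho\sqrt{G(\rho)-c^2}}=\int_1^{c_s^2/c^2}\frac{\Xi(c^2\tau)\,d\tau}{\tau\sqrt{\tau-1}}.$$
Differentiating,
$$P'(c)=2\int_{c^2}^{c_s^2}\frac{\Xi'(g)}{\sqrt{g-c^2}}\,dg<0.$$
This formula extends to $c<0$ by reflection and to $c=0$ by continuity. Theorem 2 applies. ∎
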